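\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\uM}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Solymosi's inequality for difference sets and for energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multiplicative energy of a finite set $A$ in a field of characteristic zero is $O(|A-A|^2\log|A|)$. This is the analogue for differences of Solymosi's sum-product inequality, and it is sharp. It gives the exponent $4/3$ in the difference-product problem. We also obtain the exponent $8/3$ in the Balog--Wooley low-energy decomposition, and the same results in $\F_q((T))$. The exponential sum of $A\times A$ is decomposed according to the slopes of its frequencies and compared in $L^4$ with an angular square function. The comparison rests on an estimate of Szemer\'edi--Trotter type for families of strips with arbitrary directions and widths.
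\end{abstract}

\maketitle

\section{Introduction}

The sum-product problem originates in the work of Erd\H{o}s and Szemer\'edi \cite{ES}. For a finite set $A$ of nonzero numbers, it asks to what extent one of the sets $A+A$, $A-A$ and one of the sets $AA$, $A/A$ can be small simultaneously. A finer formulation uses the energies
\[
E_+(A)=\#\{(a,b,c,d)\in A^4: a+b=c+d\},\qquad
E_\times(A)=\#\{(a,b,c,d)\in A^4: ab=cd\}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
E_+(A)\ge \frac{|A|^4}{|A\pm A|},\qquad E_\times(A)\ge \frac{|A|^4}{\min\{|AA|,|A/A|\}}.
\end{equation}

Elekes \cite{El} deduced $\max\{|A\pm A|,|AA|\}\gtrsim |A|^{5/4}$ from the Szemer\'edi--Trotter theorem \cite{ST}. The next landmark was Solymosi's inequality \cite{So},
\begin{equation}\label{eq:Sol}
E_\times(A)\lesssim |A+A|^2\log (2|A|),
\end{equation}
which gives the exponent $4/3$ for sums and products of real numbers. Konyagin and Rudnev \cite{KR} extended it to $\C$. Small improvements on $4/3$, all built on Solymosi's argument, were found by Konyagin and Shkredov \cite{KS1,KS2} and refined in \cite{RShS,Sh,RS,Bl,Cu}. In the other direction, the conjectured exponent $2$ is now known to fail over the reals \cite{BSSZ}.

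The proof of \eqref{eq:Sol} covers $A\times A$ by rays from the origin, and uses the fact that the sum of two points on neighbouring rays lies between them. Differences have no such property. Nor does the argument say anything about $E_+(A)$, which involves all pairs of rays. Two questions have therefore remained open.

The first is whether \eqref{eq:Sol} holds with $A-A$ in place of $A+A$, and in particular whether the exponent $4/3$ holds for differences. Ignoring $o(1)$ terms, Konyagin and Rudnev \cite{KR} obtained the exponent $1+\frac{11}{39}$ for $\max\{|A-A|,|AA|\}$ and $1+\frac9{31}$ for $\max\{|A-A|,|A/A|\}$. For real sets Shakan \cite{Sh} raised these to $1+\frac7{24}$ and $1+\frac3{10}$. The best bounds known to us remain close to these values.

The second is whether \eqref{eq:Sol} has a counterpart stated purely in terms of energies. Balog and Wooley \cite{BW} showed that every finite real set has a partition $A=B\sqcup C$ with
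\begin{equation}\label{eq:BW}
\max\{E_+(B),E_\times(C)\}\le |A|^{3-\delta+o(1)},
\end{equation}
where $\delta=\frac2{33}$, and that $\delta$ cannot exceed $\frac23$. The exponent was improved to $\frac15$ in \cite{KS2}, to $\frac14$ in \cite{RShS}, to $\frac7{26}$ in \cite{Sh} and to $\frac3{11}$ in \cite{Xu}. By \eqref{eq:CS}, the estimate \eqref{eq:BW} implies the sum-product exponent $1+\delta$. Thus $\delta=\frac14$ corresponds to the bound of Elekes, and the value corresponding to Solymosi's bound is $\delta=\frac13$.

In this article we answer both questions affirmatively. The argument does not use an ordering of the field, so it also applies in $\F_q((T))$. There Bloom and Jones \cite{BJ} proved the sum-product exponent $\frac65-o(1)$. For recent incidence estimates in general fields of positive characteristic, see \cite{Le,MX}.

\subsection{Main results and method of proof}

Let $\Bbbk$ be either a field of characteristic zero or $\F_q((T))$. Implicit constants are absolute in the first case and depend only on $q$ in the second.

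\begin{theorem}\label{thm:main}
Every finite nonempty set $A\subset\Bbbk\setminus\{0\}$ satisfies the following estimates:
\begin{enumerate}[(i)]
\item $E_\times(A)\lesssim |A\pm A|^2\log(2|A|)$, for either choice of sign;
\item $E_+(A)^2\lesssim |A|^4\,|A/A|$;
\item $E_+(A)^2\lesssim |A|^4\,|AA|\log(2|A|)$.
\end{enumerate}
\end{theorem}

Together with \eqref{eq:CS}, this gives the following.

\begin{coro}\label{cor:diff}
For $A$ as above,
\[
|A\pm A|^2|A/A|\gtrsim|A|^4,\qquad |A\pm A|^2|AA|\gtrsim\frac{|A|^4}{\log(2|A|)}.
\]
In particular, $\max\{|A-A|,|AA|\}\gtrsim |A|^{4/3}(\log (2|A|))^{-1/3}$.
\end{coro}

\begin{theorem}\label{thm:BW}
Let $A\subset\Bbbk\setminus\{0\}$ be finite and nonempty, and let $K\ge1$. There is a partition $A=B\sqcup C$ such that
\[
E_+(B)\le \frac{|A|^3}{K},\qquad E_\times(C)\lesssim K^2|A|^2\log(2|A|).
\]
In particular, for $K^3=|A|/\log(2|A|)$, both energies are $\lesssim |A|^{8/3}(\log(2|A|))^{1/3}$.
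\end{theorem}

\begin{remark}
For $A=\{1,\dots,n\}$ one has $E_\times(A)\approx n^2\log n$, $E_+(A)\approx n^3$ and $|A/A|\approx n^2$. Hence (i) and (ii) are sharp up to constants, and (iii) is sharp up to logarithms. Estimate (iii) improves on the trivial bound whenever $|AA|\le |A|^{2-\varepsilon}$ and $A$ is large. For very small product sets, better bounds are known \cite{MRSS}. The example $A=\F_q\setminus\{0\}$ shows that the constants must depend on $q$.

We do not determine the optimal exponent in the difference-product problem or in \eqref{eq:BW}. We also do not improve the exponents slightly above $4/3$ that are known for sums of real numbers.
\end{remark}

The use of an angular square function is taken from the work of Roncal, Shrivastava, Shuin and Zheng \cite{RSSZ} on the bilinear cone multiplier in the plane. They resolve their operator according to a slope parameter and reduce it to an $L^4$ estimate for a square function over thin angular regions. Following C\'ordoba \cite{Co} and Carbery \cite{Ca}, they prove that estimate by combining orthogonality for products of two angular pieces with bounds for the overlap of rectangles in physical space.

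We consider instead the exponential sum with frequencies in $A\times A$, whose $L^4$ norm encodes $E_+(A)$. The angular regions collapse to lines through the origin, and the numbers of frequencies on these lines encode $E_\times(A)$. The inequality we need runs in the direction opposite to the one in \cite{RSSZ}, since it bounds the sum by the square function, and we prove it from the beginning.

The main new ingredient is a bound for the density of points lying in many strips, Proposition~\ref{prop:strips}. Its proof thickens the strips by a Calder\'on--Zygmund stopping time and compares them three at a time by Cramer's rule. It also separates a counting function into its mean and an oscillating part, as in the work of Guth, Solomon and Wang \cite{GSW} on well-spaced tubes. No spacing condition is needed here.

\subsection*{Organization of the paper}

Figure~\ref{fig:scheme} shows how the statements depend on one another. Sections~\ref{sec:dec} and~\ref{sec:BW} reduce the theorems to two analytic propositions. These are deduced in Section~\ref{sec:L4} from the estimate for strips, which is proved in Section~\ref{sec:strips}. Elementary facts about mean values are collected in Appendix~\ref{ap:means}.

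\begin{figure}[ht]
\centering
\begin{tikzpicture}[box/.style={draw,rounded corners,align=center,text width=3.7cm,font=\small}]
\node[box] (a) at (0,0) {Theorem~\ref{thm:main} (i), (ii)\\ Section~\ref{sec:dec}};
\node[box] (b) at (6,0) {Theorems~\ref{thm:BW} and~\ref{thm:main} (iii)\\ Section~\ref{sec:BW}};
\node[box] (c) at (3,-1.5) {Propositions~\ref{prop:L4}, \ref{prop:off}\\ Section~\ref{sec:L4}};
\node[box] (d) at (3,-3) {Proposition~\ref{prop:strips}\\ Section~\ref{sec:strips}};
\draw[->,thick] (a)--(c);
\draw[->,thick] (b)--(c);
\draw[->,thick] (c)--(d);
\end{tikzpicture}
\caption{Structure of the argument. Arrows denote reductions.}\label{fig:scheme}
\end{figure}

\subsection*{Notation}
The relation $X\lesssim Y$ means $X\le cY$ for a constant $c$ as described before Theorem~\ref{thm:main}, and $X\approx Y$ means $X\lesssim Y\lesssim X$. We put $s_+=\max\{s,0\}$.

A finitely generated field of characteristic zero embeds in $\C$. From now on we therefore assume that $\Bbbk=\C$ or $\Bbbk=\F_q((T))$, with its usual absolute value. Haar measure on $\Bbbk$ or $\Bbbk^2$ is denoted by $m$.

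\section{Decomposition along slopes. Proof of Theorem \ref{thm:main} (i) and (ii)}\label{sec:dec}

Fix a nontrivial continuous additive character $\chi$ of $\Bbbk$. A trigonometric polynomial on $\Bbbk^d$, $d=1,2$, is a finite sum $\sum_\xi c_\xi\chi(\xi\cdot x)$. Let $\Omega_L$ be the set of points in $\Bbbk^d$ all of whose coordinates have absolute value at most $L$. For a bounded real measurable function $h$ define
\[
\uM h=\limsup_{L\to\infty}\frac1{m(\Omega_L)}\int_{\Omega_L}h.
\]
When the limit exists we call it $\M h$, also for complex $h$, and we put $\|h\|_p=(\M|h|^p)^{1/p}$.

By Lemma~\ref{lem:ap}, the mean exists for every continuous function of finitely many trigonometric polynomials, and the mean of a trigonometric polynomial is its constant term. In particular Parseval's identity holds, and
\begin{equation}\label{eq:energy}
\Big\|\sum_{a\in A}\chi(a\,\cdot)\Big\|_4^4=E_+(A).
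\end{equation}

Let $\lambda_1,\dots,\lambda_N\in\Bbbk$ be distinct, and let $f_1,\dots,f_N$ be trigonometric polynomials on $\Bbbk$ without constant term. For $x=(x_1,x_2)\in\Bbbk^2$ set
\begin{equation}\label{eq:setup}
\pi_i(x)=x_1+\lambda_ix_2,\qquad F_i=f_i\circ\pi_i,\qquad F=\sum_{i=1}^NF_i,\qquad F^*=\max_i|F_i|.
\end{equation}
The frequencies of $F_i$ are nonzero points of the line through the origin with slope $\lambda_i$. Different lines meet only at the origin, and a vector is a sum of points from two given distinct lines in only one way. Hence
\begin{equation}\label{eq:biorth}
\|F\|_2^2=\sum_i\|f_i\|_2^2,\qquad \|F_iF_j\|_2=\|f_i\|_2\|f_j\|_2\quad (i\ne j).
\end{equation}

Both theorems will follow from the next two estimates. Their constants do not depend on $N$ or on the slopes.

\begin{proposition}\label{prop:L4}
In the setting \eqref{eq:setup},
\[
\big\|(|F|-20F^*)_+\big\|_4\lesssim N^{1/4}\|F\|_2.
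\]
Consequently,
\begin{equation}\label{eq:ros}
\|F\|_4^4\lesssim N\|F\|_2^4+\sum_i\|F_i\|_4^4.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:off}
In the setting \eqref{eq:setup}, let $O_+=\sum_{i\ne j}F_iF_j$ and $O_-=\sum_{i\ne j}F_i\overline{F_j}$. Then
\[
\|O_\pm\|_2\lesssim N^{1/2}\|F\|_2^2.
\]
\end{proposition}

In terms of the angular square function $S=(\sum_i|F_i|^2)^{1/2}$, we have $O_-=|F|^2-S^2$, and \eqref{eq:ros} implies $\|F\|_4\lesssim N^{1/4}\|S\|_4$. The power of $N$ is optimal, as one sees over $\C$ by taking $\lambda_i=i$ for $1\le i\le N$ and $f_i=\chi$.

For a finite nonempty set $Y\subset\Bbbk\setminus\{0\}$, let $Y_\lambda=\{a\in Y:\lambda a\in Y\}$. Then
\[
\sum_\lambda|Y_\lambda|=|Y|^2,\qquad \sum_\lambda|Y_\lambda|^2=E_\times(Y).
\]
By dyadic pigeonholing there are an integer $1\le t\le|Y|$ and distinct slopes $\lambda_1,\dots,\lambda_N$ such that
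\begin{equation}\label{eq:popular}
t\le|Y_{\lambda_i}|<2t,\qquad E_\times(Y)\lesssim Nt^2\log(2|Y|).
\end{equation}
We take $f_i(u)=\sum_{a\in Y_{\lambda_i}}\chi(au)$ in \eqref{eq:setup}. Then $F$ is the exponential sum over a subset of $Y\times Y$ with at least $Nt$ elements, and
\begin{equation}\label{eq:sizes}
\|F\|_2^2\le 2Nt,\qquad F^*\le 2t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (ii)]
For (i), apply the construction above with $Y=A$. It suffices to prove $Nt^2\lesssim|A\pm A|^2$. This is clear if $N=1$, since $t\le|A|\le|A\pm A|$.

If $N\ge2$, the coefficients of $O_\pm$ are nonnegative and are supported in $(A\pm A)\times(A\pm A)$. Their sum is at least $N(N-1)t^2\ge N^2t^2/2$. By the Cauchy--Schwarz inequality, Proposition~\ref{prop:off} and \eqref{eq:sizes},
\[
N^4t^4\le 4|A\pm A|^2\|O_\pm\|_2^2\lesssim|A\pm A|^2N^3t^2,
\]
as required.

For (ii), use instead all $N=|A/A|$ slopes, again with $f_i(u)=\sum_{a\in A_{\lambda_i}}\chi(au)$. Now $F$ is the exponential sum over the whole of $A\times A$, so
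\[
\|F\|_4^4=E_+(A)^2,\qquad \|F\|_2^2=|A|^2,\qquad \sum_i\|F_i\|_4^4\le\sum_i|A_{\lambda_i}|^3\le|A|^4.
\]
The claim follows from \eqref{eq:ros}.
\end{proof}

\section{A variational splitting: proof of Theorem \ref{thm:BW} and Theorem \ref{thm:main} (iii)}\label{sec:BW}

The partition is obtained by convex optimization, in the spirit of the duality arguments surveyed by Gowers \cite{Go}. In the next lemma, the coefficient of $\phi$ at $a$ means the coefficient of $\chi(a\,\cdot)$.

\begin{lemma}\label{lem:split}
Let $A\subset\Bbbk$ have $n\ge1$ elements and let $K\ge1$. There are a partition $A=B\sqcup C$ and a trigonometric polynomial $\phi$ on $\Bbbk$ with nonnegative coefficients, whose coefficient at each point of $C$ is at least $1$, such that
\[
E_+(B)\le n^3/K,\qquad\|\phi\|_{4/3}\le(nK)^{1/4},\qquad\|\phi\|_1\le K^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau=n^2/K$. For $w:A\to[0,1]$, extended by zero, put $\widehat w(u)=\sum_aw(a)\chi(au)$. Choose $w$ in the compact set $[0,1]^A$ to maximize
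\[
\tau\sum_aw(a)-\frac14\|\widehat w\|_4^4
=\tau\sum_aw(a)-\frac14\sum_{a+b=c+d}w(a)w(b)w(c)w(d).
\]
Let $r(a)=\sum_{c+d-b=a}w(b)w(c)w(d)$. This is the coefficient of $|\widehat w|^2\widehat w$ at $a$. The derivative of the functional with respect to $w(a)$ is $\tau-r(a)$. So, for $a\in A$,
\[
w(a)>0\ \Longrightarrow\ r(a)\le\tau,\qquad\quad w(a)<1\ \Longrightarrow\ r(a)\ge\tau.
\]
The first implication gives
\[
\|\widehat w\|_4^4=\sum_aw(a)r(a)\le\tau n.
\]

Set $B=\{a\in A:w(a)=1\}$, $C=A\setminus B$ and $\phi=\tau^{-1}|\widehat w|^2\widehat w$. Then $E_+(B)\le\|\widehat w\|_4^4\le n^3/K$. The second implication gives the assertion about the coefficients of $\phi$. Finally,
\[
\|\phi\|_{4/3}=\frac{\|\widehat w\|_4^3}{\tau}\le\frac{(\tau n)^{3/4}}{\tau}=(nK)^{1/4},\qquad
\|\phi\|_1\le\frac{\|\widehat w\|_2\|\widehat w\|_4^2}{\tau}\le\frac{n}{\tau^{1/2}}=K^{1/2}.\qedhere
\]
\end{proof}

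\subsection{Proof of Theorem \ref{thm:BW}}

Let $n=|A|$ and take $B$, $C$, $\phi$ from Lemma~\ref{lem:split}. We may assume that $C$ is nonempty. Apply \eqref{eq:popular} with $Y=C$. It suffices to show that $Nt^2\lesssim K^2n^2$.

The polynomial $\Phi(x)=\phi(x_1)\phi(x_2)$ has coefficients at least $1$ on $C\times C$, and $\|\Phi\|_p=\|\phi\|_p^2$. By Parseval's identity, H\"older's inequality, Proposition~\ref{prop:L4} and \eqref{eq:sizes},
\begin{align*}
Nt\le\M(F\overline\Phi)&\le 20\,(\sup F^*)\,\|\Phi\|_1+\big\|(|F|-20F^*)_+\big\|_4\|\Phi\|_{4/3}\\
&\le 40\,tK+c\,N^{3/4}t^{1/2}(nK)^{1/2},
\end{align*}
with $c\lesssim1$. If $N\le80K$, then $Nt^2\le80Kn^2\le 80K^2n^2$. Otherwise the first term on the right is at most $Nt/2$. In that case $N^{1/4}t^{1/2}\lesssim(nK)^{1/2}$, which is the desired bound. \qed

\subsection{Proof of Theorem \ref{thm:main} (iii)}

Let $D=|AA|\log(2|A|)$. We claim that every nonempty $A'\subset A$ has a subset $B$ with
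\begin{equation}\label{eq:half}
|B|\ge|A'|/2,\qquad E_+(B)\lesssim|A'|^2D^{1/2}.
\end{equation}
Put $K=c|A'|D^{-1/2}$, where $c>0$ is a small constant. If $K<1$, take $B=A'$ and use $E_+(A')\le|A'|^3$.

If $K\ge1$, apply Theorem~\ref{thm:BW} to $A'$. The resulting set $B$ satisfies the energy bound in \eqref{eq:half}. By \eqref{eq:CS},
\[
|C|^4\le|AA|\,E_\times(C)\lesssim DK^2|A'|^2=c^2|A'|^4.
\]
Thus $|C|\le|A'|/2$ if $c$ is small enough, which proves the claim.

Removing such subsets successively, we partition $A$ into sets $B_0,B_1,\dots$ with $E_+(B_j)\lesssim4^{-j}|A|^2D^{1/2}$. By \eqref{eq:energy} and Minkowski's inequality,
\[
E_+(A)^{1/4}\le\sum_jE_+(B_j)^{1/4}\lesssim|A|^{1/2}D^{1/8},
\]
which is (iii). \qed

\section{$L^4$ estimates: proof of Propositions \ref{prop:L4} and \ref{prop:off}}\label{sec:L4}

For $k\in\Z$, the \emph{cells of generation $k$} are defined as follows. If $\Bbbk=\C$, they are the half-open dyadic squares of side $2^k$, and we put $q=4$. If $\Bbbk=\F_q((T))$, they are the cosets of $T^{-k}\F_q[[T]]$. In both cases the cells of one generation partition $\Bbbk$, and each of them is a union of $q$ cells of the preceding generation.

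The function $|F_i|$ is constant along the lines $\pi_i=\text{const}$, so its level sets are unions of parallel strips. The following estimate controls how these overlap.

\begin{proposition}\label{prop:strips}
There is an absolute constant $C_0$ with the following property. Let $\pi_1,\dots,\pi_N$ be as in \eqref{eq:setup}, let $X_1,\dots,X_N\subset\Bbbk$ be open, and let $\gamma_1,\dots,\gamma_N>0$. Suppose that, for some $k_0$,
\[
m(X_i\cap Q)\le\gamma_i\,m(Q)\quad\text{for all $i$ and all cells $Q$ of generation $k_0$}.
\]
Set $G=\sum_i\one_{X_i}\circ\pi_i$ and $g=\sum_i\gamma_i$. Then, for every $\nu\ge\max\{6,C_0g\}$,
\[
\uM\one_{\{G\ge\nu\}}\lesssim\frac{g^2}{\nu^3}.
\]
\end{proposition}

We assume this result in the present section and prove it in the next.

\subsection{Proof of Proposition \ref{prop:L4}}

Write $\sigma=\|F\|_2$. For $k\in\Z$ choose a continuous function $\varphi_k$ with $\one_{(2^k,\infty)}\le\varphi_k\le\one_{(2^{k-1},\infty)}$, and define
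\[
G_k(x)=\#\{i:|F_i(x)|>2^k\},\qquad g_k=\sum_i\M\varphi_k(|f_i|).
\]
For $s\ge0$ we have $\sum_k2^k\varphi_k(s)\le4s$ and $\sum_k4^k\varphi_k(s)\le6s^2$. In view of \eqref{eq:biorth},
\begin{equation}\label{eq:gk}
\sum_k2^kg_k\le4\sum_i\|f_i\|_1\le4N^{1/2}\sigma,\qquad\sum_k4^kg_k\le6\sigma^2.
\end{equation}

Let $G_k'$ equal $G_k$ at the points where both $G_k\ge6$ and $G_k>C_0g_k$, and let it vanish elsewhere. We claim that
\begin{equation}\label{eq:weak}
\uM\one_{\{G_k'\ge\nu\}}\lesssim g_k^2\,\nu^{-3}\qquad\text{for all }\nu>0.
\end{equation}
Indeed, $\{G_k'\ge\nu\}=\{G_k\ge\nu'\}$, where $\nu'$ is the least integer with $\nu'\ge\max\{\nu,6\}$ and $\nu'>C_0g_k$. Given $\eta>0$, Lemma~\ref{lem:ap} shows that the open sets $X_i=\{|f_i|>2^k\}$ satisfy the hypothesis of Proposition~\ref{prop:strips} with $\gamma_i=\M\varphi_k(|f_i|)+\eta$, provided that $k_0$ is large. For small $\eta$ we still have $\nu'\ge C_0\sum_i\gamma_i$. Applying the proposition and letting $\eta\to0$ gives \eqref{eq:weak}.

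\subsubsection{The contribution of the rich points}

Consider the bounded function $H_0=\sum_k2^kG_k'$. We show that
\begin{equation}\label{eq:H0}
\uM H_0^4\lesssim N\sigma^4.
\end{equation}
Fix $l\in\Z$. Since $G_k'\le N$, the terms with $k\le l$ contribute at most $2^{l+1}N$ to $H_0$. Moreover $\sum_{j\ge1}2^{-j/6}<9$. Hence, if $H_0(x)>2^{l+2}N$, there is $j\ge1$ with
\[
2^{l+j}G'_{l+j}(x)>\tfrac19\,2^{-j/6}\,2^{l+1}N,\qquad\text{and so}\qquad G'_{l+j}(x)\ge\tfrac15\,2^{-7j/6}N.
\]
Only finitely many $j$ can occur, because $G_k=0$ for large $k$. By \eqref{eq:weak},
\[
(2^lN)^4\,\uM\one_{\{H_0>2^{l+2}N\}}\lesssim 2^{4l}N\sum_{j\ge1}2^{7j/2}g_{l+j}^2=N\sum_{j\ge1}2^{-j/2}\big(4^{l+j}g_{l+j}\big)^2.
\]
For each $l_0\in\Z$ we have
\[
H_0^4\le(2^{l_0+2}N)^4+\sum_{l\ge l_0}(2^{l+3}N)^4\one_{\{H_0>2^{l+2}N\}},
\]
and this sum has finitely many nonzero terms. Taking upper means and letting $l_0\to-\infty$, we obtain
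\[
\uM H_0^4\lesssim N\sum_k(4^kg_k)^2.
\]
Now \eqref{eq:H0} follows from \eqref{eq:gk}.

\subsubsection{Conclusion}

By the definition of $G_k'$,
\[
G_k\le G_k'+C_0g_k+5\cdot\one_{\{F^*>2^k\}}.
\]
For $s>0$ we have $s\le\sum_{2^k<s}2^k\le2s$. Therefore, by \eqref{eq:gk},
\[
|F|\le\sum_k2^kG_k\le H_0+4C_0N^{1/2}\sigma+10F^*.
\]
At a point where $|F|>8C_0N^{1/2}\sigma$, this gives $|F|\le2H_0+20F^*$. At every other point, $|F|^4\le64C_0^2N\sigma^2|F|^2$. Thus
\[
(|F|-20F^*)_+^4\le16H_0^4+64C_0^2N\sigma^2|F|^2
\]
everywhere. Taking means and using \eqref{eq:H0} proves the first assertion. Estimate \eqref{eq:ros} follows since $(F^*)^4\le\sum_i|F_i|^4$. \qed

\subsection{Proof of Proposition \ref{prop:off}}

Let
\[
H=(|F|-20F^*)_+,\qquad Z=\Big(\sum_{i\ne j}|F_i|^2|F_j|^2\Big)^{1/2}.
\]
By \eqref{eq:biorth}, $\|Z\|_2\le\|F\|_2^2$. In view of Proposition~\ref{prop:L4}, it suffices to prove the pointwise estimate
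\begin{equation}\label{eq:point}
|O_\pm|\le44N^{1/2}Z+5H^2.
\end{equation}

Fix a point and an index $i$ with $|F_i|=F^*$ there. Put $F'=F-F_i$ and $b=\sum_{j\ne i}|F_j|$. Then $|F'|\le b$, and $F^*b\le N^{1/2}Z$ by the Cauchy--Schwarz inequality. The identities
\[
O_+=2F_iF'+(F')^2-\sum_{j\ne i}F_j^2,\qquad O_-=2\operatorname{Re}(F_i\overline{F'})+|F'|^2-\sum_{j\ne i}|F_j|^2
\]
show that $|O_\pm|\le3F^*b+|F'|^2$.

If $|F|\le40F^*$, then $|F'|\le41F^*$, so $|F'|^2\le41F^*b$. If $|F|>40F^*$, then $|F'|\le\frac{41}{40}|F|\le\frac{41}{20}H$, so $|F'|^2\le5H^2$. In both cases \eqref{eq:point} holds. \qed

\section{Overlap of strips: proof of Proposition \ref{prop:strips}}\label{sec:strips}

For a cell $I$ define
\[
I^*=\{u+v+w:\ u\in I,\ |v|\le\diam I,\ |w|\le\diam I\}.
\]
In $\F_q((T))$ we have $I^*=I$. In $\C$ the set $I^*$ lies in the $7\times7$ block of squares centred at $I$. In both cases:
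\begin{itemize}
\item $m(I^*)\le49\,m(I)$, and $I\subset J$ implies $I^*\subset J^*$;
\item each cell $Q$ meets $J^*$ for at most $49$ cells $J$ of its own generation.
\end{itemize}

For $i\ne j$, an \emph{$(i,j)$-box} is a set $R=\pi_i^{-1}(I)\cap\pi_j^{-1}(J)$, where $I$ and $J$ are cells. The map $(\pi_i,\pi_j)$ is a linear automorphism of $\Bbbk^2$, so it multiplies Haar measure by a constant. Hence
\begin{equation}\label{eq:product}
\frac1{m(R)}\int_R(h\circ\pi_i)(h'\circ\pi_j)=\Big(\frac1{m(I)}\int_Ih\Big)\Big(\frac1{m(J)}\int_Jh'\Big).
\end{equation}
The boxes formed from cells of generation at most $k_0$ have bounded diameter. The bound depends on $k_0$ and on the slopes, but its value will play no role.

We may assume that $N\ge6$, since otherwise $\{G\ge\nu\}$ is empty. Set
\[
C_1=24\cdot49^2,\qquad C_0=2C_1,\qquad\kappa=\frac{C_1g}{\nu}\le\frac12.
\]
At most $g/\kappa\le\nu/2$ indices satisfy $\gamma_i>\kappa$, and we discard them. In the rest of the proof all indices satisfy $\gamma_i\le\kappa$. Each point of $\{G\ge\nu\}$ lies in $\pi_i^{-1}(X_i)$ for at least $\nu/2$ of the remaining indices.

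\subsection{Thickening the strips}

Let $\mathcal I_i$ be the family of maximal cells $I$ of generation at most $k_0$ with $m(X_i\cap I)>\kappa\, m(I)$. These cells are disjoint. They cover $X_i$, because $X_i$ is open and $\kappa<1$. None of them has generation $k_0$, because $\gamma_i\le\kappa$. Comparing each with its parent gives
\begin{equation}\label{eq:CZ}
\kappa\,m(I)<m(X_i\cap I)\le q\kappa\,m(I),\qquad I\in\mathcal I_i.
\end{equation}
Let $u_i$ be the indicator function of $\bigcup_{I\in\mathcal I_i}I^*$, and define
\[
U=\sum_iu_i\circ\pi_i,\qquad W=\{U\ge\nu/12\}.
\]

\begin{lemma}\label{lem:L2}
We have $\uM(U^2\one_W)\le\nu/6$.
\end{lemma}

\begin{proof}
Let $\bar u_i$ be the function that equals, on each cell $Q$ of generation $k_0$, the average of $u_i$ over $Q$. A cell $I\in\mathcal I_i$ with $I^*\cap Q\neq\emptyset$ lies in one of at most $49$ cells $J$ of generation $k_0$. For each such $J$, by \eqref{eq:CZ},
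\[
\sum_{I\in\mathcal I_i,\ I\subset J}m(I^*)\le\frac{49}{\kappa}\,m(X_i\cap J)\le\frac{49\gamma_i}{\kappa}\,m(Q).
\]
Therefore $\bar u_i\le\beta_i:=49^2\gamma_i/\kappa$ everywhere, and $\sum_i\beta_i\le49^2g/\kappa=\nu/24$.

Put $v_i=(u_i-\bar u_i)\circ\pi_i$ and $V=\sum_iv_i$. On $W$ we have $V\ge U-\nu/24\ge U/2$.

Consider the partition of $\Bbbk^2$ into $(i,j)$-boxes formed from cells of generation $k_0$. By \eqref{eq:product}, the function $v_iv_j$ has average zero over each of these boxes, and $v_i^2$ has average at most $\beta_i$. Lemma~\ref{lem:local} gives $\uM(v_iv_j)\le0$ for $i\ne j$, and $\uM v_i^2\le\beta_i$. Consequently
\[
\uM(U^2\one_W)\le4\,\uM V^2\le4\sum_i\beta_i\le\nu/6.\qedhere
\]
\end{proof}

\subsection{Boxes contained in the thickened rich set}

For $i<j$, let $\mathcal R_{ij}$ be the family of those boxes $\pi_i^{-1}(I)\cap\pi_j^{-1}(J)$, with $I\in\mathcal I_i$ and $J\in\mathcal I_j$, that are contained in $W$. The members of $\mathcal R_{ij}$ are pairwise disjoint. Write $W_{ij}$ for their union.

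\begin{lemma}\label{lem:cramer}
The following pointwise inequality holds:
\[
\frac{\nu^2}{72}\,\one_{\{G\ge\nu\}}\le\sum_{i<j}\one_{W_{ij}}\,(\one_{X_i}\circ\pi_i)\,(\one_{X_j}\circ\pi_j).
\]
\end{lemma}

\begin{proof}
Let $G(x)\ge\nu$, and let $\mathcal J$ be the set of remaining indices $i$ with $\pi_i(x)\in X_i$. Its cardinality $n$ satisfies $n\ge\nu/2\ge3$. For $i\in\mathcal J$, let $I_i\in\mathcal I_i$ be the cell containing $\pi_i(x)$. Choose $\delta_i\in\Bbbk$ with $|\delta_i|=\diam I_i$, and consider the linear form $\ell_i=\pi_i/\delta_i$. Put
\[
R_{ij}=\pi_i^{-1}(I_i)\cap\pi_j^{-1}(I_j).
\]
For $y\in R_{ij}$ we have $|\ell_i(y-x)|\le1$ and $|\ell_j(y-x)|\le1$.

To each three-element subset of $\mathcal J$ assign one of its pairs $\{i,j\}$ for which $|\det(\ell_i,\ell_j)|$ is largest. If $k$ is the third index, Cramer's rule gives
\[
\ell_k=a\ell_i+b\ell_j,\qquad|a|\le1,\quad|b|\le1.
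\]
For every $y\in R_{ij}$ it follows that
\[
\pi_k(y)=\pi_k(x)+\delta_ka\,\ell_i(y-x)+\delta_kb\,\ell_j(y-x)\in I_k^*.
\]
So, if $d_{ij}$ is the number of triples assigned to $\{i,j\}$, then $U\ge2+d_{ij}$ throughout $R_{ij}$.

We have $d_{ij}\le n-2$, and
\[
\sum_{\{i,j\}\subset\mathcal J}d_{ij}=\binom n3=\frac{n-2}{3}\binom n2.
\]
Hence at least $\frac16\binom n2\ge n^2/18\ge\nu^2/72$ pairs satisfy $d_{ij}\ge(n-2)/6$. For each of them, $U\ge n/6\ge\nu/12$ on $R_{ij}$, that is, $R_{ij}\in\mathcal R_{ij}$. Since $x\in R_{ij}$, each such pair contributes $1$ to the right-hand side at $x$.
\end{proof}

\subsection{Completion of the proof}

By \eqref{eq:product} and \eqref{eq:CZ}, the average of $(\one_{X_i}\circ\pi_i)(\one_{X_j}\circ\pi_j)$ over each box in $\mathcal R_{ij}$ is at most $(q\kappa)^2$. Lemma~\ref{lem:local} yields
\[
\uM\Big(\one_{W_{ij}}\big[(\one_{X_i}\circ\pi_i)(\one_{X_j}\circ\pi_j)-(q\kappa)^2\big]\Big)\le0.
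\]
Also $\one_{W_{ij}}\le(u_i\circ\pi_i)(u_j\circ\pi_j)\one_W$, so that $\sum_{i<j}\one_{W_{ij}}\le U^2\one_W$. Combining these facts with Lemmas~\ref{lem:cramer} and~\ref{lem:L2} and the subadditivity of $\uM$, we get
\[
\frac{\nu^2}{72}\,\uM\one_{\{G\ge\nu\}}\le(q\kappa)^2\,\uM\Big(\sum_{i<j}\one_{W_{ij}}\Big)\le(q\kappa)^2\,\frac\nu6.
\]
Since $\kappa=C_1g/\nu$, this says that
\[
\uM\one_{\{G\ge\nu\}}\le12\,q^2C_1^2\,\frac{g^2}{\nu^3}.
\]
Proposition~\ref{prop:strips} is proved, and with it Theorems~\ref{thm:main} and~\ref{thm:BW}. \qed

\appendix
\section{Mean values}\label{ap:means}

We call a function \emph{almost periodic} if it is a uniform limit of trigonometric polynomials. The following facts are standard.

\begin{lemma}\label{lem:ap}
A continuous function of finitely many trigonometric polynomials is almost periodic. Every almost periodic function has a mean, and the mean of a trigonometric polynomial is its constant term. If $h,h'$ are almost periodic on $\Bbbk$, then
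\[
\M(h\circ\pi_i)=\M h,\qquad\M\big(h(x_1)h'(x_2)\big)=\M h\cdot\M h',
\]
and the averages of $h$ over the cells of generation $k$ converge to $\M h$ as $k\to\infty$, uniformly in the cell.
\end{lemma}

\begin{proof}
The first assertion follows from the Weierstrass approximation theorem. By linearity and uniform approximation, the others need only be checked for characters.

Let $a\ne0$. In $\C$, the average of $\chi(a\,\cdot)$ over any square of side $L$, or any disc of radius $L$, is $O_a(1/L)$. In $\F_q((T))$, its average over every sufficiently large ball is zero, since the character is nontrivial on the corresponding subgroup. A character of $\Bbbk^2$ is a product of two characters of $\Bbbk$, and the remaining assertions follow.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\mathcal P$ be a countable family of disjoint measurable subsets of $\Bbbk^2$ with uniformly bounded diameters. Let $h$ be a bounded real measurable function that vanishes outside their union. If $\int_Ph\le0$ for every $P\in\mathcal P$, then $\uM h\le0$.
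\end{lemma}

\begin{proof}
Let $d$ bound the diameters in the maximum norm. The sets $P\subset\Omega_L$ make a nonpositive contribution to $\int_{\Omega_L}h$. It remains to consider those that meet both $\Omega_L$ and its complement. In $\F_q((T))$ there are none once $L\ge d$. In $\C$ they lie in $\Omega_{L+d}\setminus\Omega_{L-d}$, which has measure $o(m(\Omega_L))$.
\end{proof}

\end{document}
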